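# The cogrowth series of the Heisenberg group is differentially transcendental

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cogrowth series of the discrete Heisenberg group satisfies no algebraic differential equation, for every finite symmetric generating set. This answers negatively the question of Katzarkov, Kontsevich and Stanley whether cogrowth series of linear groups are always D-algebraic. It also settles the problem, raised by Pak–Soukup and by Bodart, of whether the Heisenberg series is D-finite.

## 1. Introduction

Let $S=S^{-1}$ be a finite generating set of a group. The *cogrowth series* is $\sum c_nz^n$, where $c_n$ counts the words of length $n$ in $S$ that represent the identity. A series is *D-finite* if it satisfies a nontrivial linear differential equation over $\mathbb C[z]$. It is *D-algebraic* if it satisfies a nontrivial polynomial differential equation.

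### Previous results

Kontsevich asked whether cogrowth series of linear groups are always D-finite. Garrabrant and Pak [GP] showed that they are not. Bell and Mishna [BM] proved non-D-finiteness for every finitely generated amenable group that is not virtually nilpotent. For virtually abelian groups the series is a diagonal of a rational function, hence D-finite (Bishop [Bi]). Two problems remained.

1. **Nilpotent groups.** Here the leading asymptotics of $c_n$ are compatible with D-finiteness. Pak and Soukup [PS] proved that, for a very large $m$, no algorithm writes the cogrowth series of $\mathrm{UT}(m,\mathbb Z)$ as diagonals. Bodart [Bo] proved non-D-finiteness for one generating multiset of the virtually nilpotent group $H_3(\mathbb Z)\rtimes C_2$. Both papers single out the Heisenberg group $H_3(\mathbb Z)=\mathrm{UT}(3,\mathbb Z)$ as open, even for its standard generators ([PS, Remark 1.4], [Bo, final section]).

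2. **Nonlinear equations.** In response to [GP], Katzarkov, Kontsevich and Stanley independently asked whether the cogrowth series of a linear group is always D-algebraic [PS, §1.2]. Pak and Soukup obtained a counterexample in some $\mathrm{UT}(m,\mathbb Z)$, conditional on a conjecture about Diophantine equations [PS, §3.3].

### New results

Throughout, $\Gamma$ is a group with a finite normal subgroup $F$ such that $\Gamma/F$ is isomorphic to a finite-index subgroup of $H_3(\mathbb Z)$. We fix a symmetric, finitely supported probability measure $\mu$ on $\Gamma$. We assume that its values are algebraic numbers and that its support generates $\Gamma$. Put $p_n=\mu^{*n}(e)$.

**Theorem 1.** *The series $G(z)=\sum_{n\ge0}p_nz^n$ is not D-algebraic.*

**Corollary.**

(a) *For every finite symmetric generating set or multiset of $H_3(\mathbb Z)\subset \mathrm{SL}_3(\mathbb Z)$, the cogrowth series is not D-algebraic. In particular it is neither D-finite nor a diagonal.*

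(b) *For a finitely generated nilpotent group of Hirsch length at most $3$, with any finite symmetric generating set, the cogrowth series is D-algebraic if and only if the group is virtually abelian.*

For (a), take $\mu$ uniform. For (b), the torsion subgroup is finite, and the quotient is either abelian or a finite-index subgroup of $H_3(\mathbb Z)$. Apply [Bi] in the first case and Theorem 1 in the second. We make no claim about nilpotent groups of larger Hirsch length.

The obstruction lies in the complete asymptotic expansion of $p_n$. Define the formal Laplace transform
$$\mathcal L\Big(\sum_kB_k\varepsilon^k\Big)=\sum_kB_k\,k!\,n^{-k-1}.$$

**Theorem 2.** *Suppose $\mu(e)\ge\frac12$. Then $p_n$ has an asymptotic expansion $p_n\sim\mathcal L(B)$ with $B\in\overline{\mathbb Q}[\pi^2][[\varepsilon]]$, and $B$ is not D-algebraic.*

### Method and credit

We start from the idea of Nelson and Picken [NP]. For a constant connection whose components have a scalar commutator, the holonomies of two polygonal paths with the same endpoints differ by a phase given by the signed area between them. We average this holonomy over random paths.

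The result is a sum over Landau levels, which brings the numbers $\zeta(2j)$ into $B$. Because $\pi$ is transcendental, a differential equation for $B$ stays valid when $\pi$ is replaced by a free parameter. The coefficient of each power of this parameter can be continued analytically to infinity. There the exact moments of the signed area reappear, as coefficients of a logarithm. A scaling limit then gives a D-algebraic series whose coefficients grow like $e^{cn^2}$, because a loop of length $n$ can enclose area of order $n^2$. This contradicts a theorem of Maillet.

The links between signed areas, Heisenberg walks and Harper's operator are classical [BCBC, BVZ]. So are Landau level expansions and quantum Birkhoff normal forms [RB, CV]. Section 6 is motivated by the quantum periods of mathematical physics [HKT, Ga]. Stoll [St] used a transcendental leading constant to prove that a growth series is not algebraic. We prove everything we need from these sources.

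## 2. Tools and reductions

The symbol $\sim$ denotes a complete asymptotic expansion. A quantity is *negligible* if it is $O(n^{-R})$ for every $R$.

Let $k$ be a field of constants in a differential field of characteristic zero. An element $y$ is *D-algebraic over $k$* if $P(y,y',\dots,y^{(r)})=0$ for some nonzero $P\in k[Y_0,\dots,Y_r]$. Equivalently, $k(y,y',\dots)$ has finite transcendence degree over $k$. For elements of a differential domain we work in its fraction field.

The second description shows that D-algebraic elements form a differential field. It also shows that for power series and $k=\mathbb C$ we recover the definition in §1. That notion is preserved by Möbius substitutions and by replacing $d/dz$ with $z\,d/dz$.

Besides the transcendence of $\pi$, we use two published theorems.

**Maillet's theorem [Ma].** If $\sum u_nz^n\in\mathbb C[[z]]$ is D-algebraic, then $|u_n|\le C(n!)^\alpha$ for some constants $C,\alpha$.

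**Log-analytic volumes [CLR].** Let $(D_E)_{E>1}$ be a semialgebraic family of compact subsets of $\mathbb R^2$, and let $b$ be a rational function with no poles on them. For large $E$, the integral $\int_{D_E}b$ is a polynomial in $\log E$. Its coefficients are convergent Puiseux series in $1/E$, with finitely many negative exponents allowed.

This is the one-parameter case of the theorem that volumes in a globally subanalytic family are polynomials in subanalytic functions and their logarithms. It is applied to the regions under the graphs of the positive and negative parts of $\operatorname{Re}b$ and $\operatorname{Im}b$.

### Theorem 2 implies Theorem 1

Replacing $\mu$ by $(\delta_e+\mu)/2$ replaces $G(z)$ by $\frac2{2-z}G(\frac z{2-z})$. So we may assume $\mu(e)\ge\frac12$.

Put $g(s)=G(e^{-s})$ for $s>0$. By the standard expansion of the polylogarithm, the function
$$\sum_{n\ge1}k!\,n^{-k-1}e^{-ns}+(-s)^k\log s$$
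is analytic at $s=0$. Hence $p_n\sim\mathcal L(B)$ implies that $g(s)+\sum_{k\le R}B_k(-s)^k\log s$ is of class $C^R$ on $[0,\infty)$, for every $R$. So as $s\downarrow0$, the function $g$ has an asymptotic expansion
$$\hat g=u(s)-B(-s)\log s,\qquad u\in\mathbb C[[s]],$$
which may be differentiated termwise any number of times.

If $G$ is D-algebraic, then so is $\hat g\in\mathbb C((s))[\log s]$. Apply the differential automorphism $\log s\mapsto\log s+1$ and subtract. It follows that $B$ is D-algebraic, contrary to Theorem 2.

From now on $\mu(e)\ge\frac12$.

### Removing $F$

For a unitary representation $\rho$ of $\Gamma$, the operator $H=\sum\mu(g)\rho(g)$ satisfies $0\le H\le1$. For a unit vector $\psi$, put
$$\mathcal E=1-\langle H\psi,\psi\rangle=\tfrac12\sum_g\mu(g)\|\rho(g)\psi-\psi\|^2 .$$
Since the support generates $\Gamma$,
$$\|\rho(g)\psi-\psi\|=O(\sqrt{\mathcal E})\quad\text{for each fixed }g\in\Gamma,\tag{2.1}$$
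uniformly in $\rho$ and $\psi$.

Apply this to the regular representation and to the elements of $F$. It shows that $\|H\|<1$ on the orthogonal complement of the $F$-invariant vectors. Thus $p_n-|F|^{-1}\mu^{*n}(F)$ is exponentially small, and we may assume $F=1$.

## 3. The walk and its signed area

Give $\mathbb R^2\times\mathbb R$ the group law
$$(v,c)(v',c')=(v+v',\ c+c'+\tfrac12v\wedge v'),$$
where $v\wedge v'=\det(v,v')$. Every finite-index subgroup of $H_3(\mathbb Z)$ is isomorphic, for some integer $\ell\ge1$, to the group generated by
$$g_1=((1,0),0),\qquad g_2=((0,1),0),\qquad g_0=(0,1/\ell).$$
We identify $\Gamma$ with this group.

Let $(v_k,c_k)$ be independent steps with law $\mu$. Their coordinates have mean zero, since $(v,c)^{-1}=(-v,-c)$. The product of the first $n$ steps is $(V_n,C_n)$, where
$$V_n=\sum_kv_k,\qquad C_n=\sum_kc_k+\tfrac12\sum_{k<l}v_k\wedge v_l .$$
The last term is the signed area between the planar path and its chord. Put
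$$\sigma_n(\xi,\theta)=\mathbb E\,e^{i\xi\cdot V_n+i\theta C_n},\qquad \varphi_n(\theta)=\mathbb E[e^{i\theta C_n};V_n=0],$$
$$M_j(n)=[\theta^j]\varphi_n=\frac{i^j}{j!}\,\mathbb E[C_n^j;V_n=0].$$
Then
$$p_n=\frac1{2\pi\ell}\int_{-\pi\ell}^{\pi\ell}\varphi_n(\theta)\,d\theta,\qquad \varphi_n(\theta)=\frac1{4\pi^2}\int_{[-\pi,\pi]^2}\sigma_n(\xi,\theta)\,d\xi.\tag{3.1}$$

Let $\lambda(y)=\mathbb E\,e^{v_1\cdot y}$, and let $\|\xi\|$ be the distance from $\xi$ to $2\pi\mathbb Z^2$. The planar steps generate $\mathbb Z^2$ and $\mu(e)\ge\frac12$. Therefore
$$0\le\lambda(i\xi)\le e^{-c_*\|\xi\|^2}.$$
Here and below $c_*$ denotes a positive constant.

Expand $C_n^j$ into monomials, and group them by the set of step indices that occur. By independence,
$$[\theta^j]\sigma_n(\xi,\theta)=\sum_{r\le\min(2j,n)}\binom nr q_{j,r}(i\xi)\,\lambda(i\xi)^{n-r}.\tag{3.2}$$
Here $q_{j,r}(y)$ does not depend on $n$. It is a linear combination of exponentials $e^{v\cdot y}$ in which $v$ is a sum of $r$ planar steps.

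Fix $\delta=1/100$.

**Lemma 3.**

(a) *For each $k$, we have $\mathbb E|V_n|^{2k}+\mathbb E|C_n|^k=O(n^k)$.*

(b) *For $|\theta|\le\pi\ell$, we have $|\varphi_n(\theta)|\le e^{-c_*n|\theta|}$.*

(c) *The function $\sigma_n(\xi,\theta)$ is negligible, uniformly for $|\theta|\le n^{-1+\delta}$ and $\|\xi\|\ge n^{-1/2+3\delta}$.*

*Proof.* (a) It suffices to treat even $k$. A monomial of $|V_n|^{2k}$ or $C_n^k$ has at most $2k$ factors. Its mean vanishes if some step index occurs only once. The remaining monomials involve at most $k$ indices, so there are $O(n^k)$ of them.

(b) On $\ell^2(\mathbb Z^2)$ define the representation
$$(\rho(v,c)\psi)(x)=e^{i\theta(c+v\wedge x/2)}\psi(x-v).$$
Then $\varphi_n(\theta)=\langle H^n\delta_0,\delta_0\rangle$. It is enough to show that $|\theta|=O(\mathcal E)$ for every unit vector $\psi$. We may assume that $\mathcal E$ is small.

Put $U_i=\rho(g_i)$. By (2.1) for $g_0$ and $g_2g_1$, we have $|\theta|\le\pi$ and $|\langle U_2U_1\psi,\psi\rangle|\ge\frac12$. Since $U_1U_2=e^{i\theta}U_2U_1$,
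$$\tfrac12|e^{i\theta}-1|\le|\langle[U_1-1,U_2-1]\psi,\psi\rangle|\le2\|(U_1-1)\psi\|\,\|(U_2-1)\psi\|=O(\mathcal E).$$

(c) Let $n_0=\lfloor n^{1-2\delta}\rfloor$, and suppose $\|\eta\|\ge\frac12n^{-1/2+3\delta}$. By (3.2), each Taylor coefficient in $\theta$ of $\sigma_{n_0}(\eta,\theta)$ is negligible. By (a), the Taylor remainder of order $K$ is $O((n_0|\theta|)^K)=O(n^{-\delta K})$. Hence $\sigma_{n_0}(\eta,\theta)$ is negligible.

Now condition on the product $(V',C')$ of the last $n-n_0$ steps. The conditional expectation of $e^{i\xi\cdot V_n+i\theta C_n}$ has modulus $|\sigma_{n_0}(\eta,\theta)|$, where $|\eta-\xi|=|\theta||V'|/2$. By (a), $|V'|\le n^{1/2+\delta}$ outside an event of negligible probability. In that case $|\eta-\xi|\le\frac12 n^{-1/2+2\delta}$, and the previous paragraph applies. ∎

## 4. The constant connection and its Landau levels

Let $\Sigma=\mathbb E\,v_1v_1^{T}$ and $\omega=\sqrt{\det\Sigma}$, and write $\bar v=\omega^{1/2}\Sigma^{-1/2}v$. The map $v\mapsto\bar v$ has algebraic entries and determinant $1$. The covariance of $\bar v_1$ is $\omega$ times the identity.

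For real $\theta\ne0$, consider the operators on $L^2(\mathbb R)$
$$X_1=|\theta|^{1/2}x,\qquad X_2=i\operatorname{sgn}(\theta)|\theta|^{1/2}\frac d{dx},\qquad [X_1,X_2]=-i\theta .$$
They are the components of a constant connection, whose holonomy along a segment $v$ is $e^{i\bar v\cdot X}$. The area-phase relation of [NP] reads
$$e^{i\bar v\cdot X}e^{i\bar w\cdot X}=e^{i\theta\, v\wedge w/2}\,e^{i(\bar v+\bar w)\cdot X}.$$
Thus $W(v,c)=e^{i(\bar v\cdot X+c\theta)}$ is a unitary representation of $\Gamma$. Put
$$h=\sum_g\mu(g)W(g),\qquad J=\tfrac12(X_1^2+X_2^2).$$
The Hermite functions $\psi_m$, $m\ge0$, satisfy $J\psi_m=I_m\psi_m$ with $I_m=|\theta|(m+\frac12)$.

### The formal normal form

Consider the algebra over $\overline{\mathbb Q}$ generated by $X_1,X_2$ and a central invertible $\theta$, with $[X_1,X_2]=-i\theta$. Give $X_1,X_2$ weight $1$ and $\theta$ weight $2$.

Call an element *regular* if it can be written without negative powers of $\theta$. Call an element of weight $w\ge0$ *admissible* if its degree in $X_1,X_2$ is at most $3w$. Homogeneous regular elements are admissible, and products of admissible elements are admissible.

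The Taylor series of $h$ is a formal sum of regular terms,
$$\hat h=1-\omega J+(\text{weight}\ge3).$$

**Lemma 4.** *There are a formal sum $U=1+\sum_{w\ge1}U_{(w)}$, with $U_{(w)}$ admissible of weight $w$, and a power series*
$$f(I,\theta)=\omega I+(\text{terms of total degree}\ge2)$$
*with real algebraic coefficients, such that $\hat h\,U=U\,e^{-f(J,\theta)}$.*

*Proof.* Put $X_\pm=X_1\pm iX_2$, so that $[J,X_\pm]=\pm\theta X_\pm$. The operator $\theta^{-1}[J,\cdot]$ multiplies $X_+^aX_-^b\theta^k$ by $a-b$. So the regular elements of weight $w$ form the direct sum of its kernel and its image. The kernel consists of polynomials in $J$ and $\theta$.

Suppose that $w\ge3$ and that the terms of weight less than $w$ are already polynomials in $J,\theta$. Conjugate by $\exp(Y/\theta)$, where $Y$ is regular of weight $w$. This preserves regularity, because a commutator of regular elements is $\theta$ times a regular element. It leaves the lower weights unchanged and changes the term of weight $w$ by $\pm\omega\theta^{-1}[J,Y]$. Choose $Y$ to remove the component in the image.

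The antilinear anti-involution fixing $X_1,X_2,\theta$ fixes $\hat h$ and preserves the kernel and the image. We may therefore take each $Y$ skew-adjoint, which keeps the series self-adjoint.

The element $Y/\theta$ is admissible, since $w\le3(w-2)$. Let $U$ be the product of these exponentials over $w\ge3$. Then $U^{-1}\hat hU$ is a real power series in $J,\theta$, and $f$ is minus its logarithm. ∎

### The asymptotic expansions

Define polynomials $R_k$ by the formal expansion
$$e^{-nf(x/n,\,t/n)}=e^{-\omega x}\sum_{k\ge0}R_k(x,t)\,n^{-k},$$
and set
$$Z_k(t)=\frac{|t|}{2\pi}\sum_{\nu=\frac12,\frac32,\dots}e^{-\omega|t|\nu}R_k(|t|\nu,t)
=\frac1{2\pi}R_k(-\partial_\alpha,t)\,\frac{t}{2\sinh(\alpha t/2)}\bigg|_{\alpha=\omega}.\tag{4.1}$$
The second expression shows that $Z_k$ is analytic on $\mathbb R$, including at $0$, and decays exponentially.

**Proposition 5.** *As $n\to\infty$,*
$$p_n\sim\frac1{2\pi\ell}\sum_{k\ge0}n^{-k-2}\int_{\mathbb R}Z_k(t)\,dt,\qquad M_j(n)\sim\sum_{k\ge0}n^{j-k-1}[t^j]Z_k(t).$$

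*Proof.* Fix an integer $K\ge5$, and write $\approx$ for equality up to $O(n^{-\delta K})$. Implied constants may depend on $K$. In Steps 1–3, all estimates are uniform in the range
$$n^{-1-\delta}\le|\theta|\le n^{-1+\delta}.$$
Put $\tau=n^{1-7\delta}$, $m_0=\lfloor n^{9\delta}\rfloor$ and $\chi(I)=1-(1-e^{-\tau I})^K$.

*Step 1: passage to a trace.* Let $J_0(\xi)=\xi^T\Sigma\xi/(2\omega)$. Mehler's formula for the Weyl symbol of $e^{-uJ}$ gives, for $u>0$,
$$\frac{|\theta|}{2\pi}\operatorname{Tr}\big(W(v,c)e^{-uJ}\big)=\frac1{4\pi^2}\int_{\mathbb R^2}e^{i\xi\cdot v+i\theta c}\,k_u(\xi)\,d\xi,$$
where
$$k_u(\xi)=\frac{\exp\big(-\frac2\theta\tanh(u\theta/2)\,J_0(\xi)\big)}{\cosh(u\theta/2)} .$$
Since $h^n=\mathbb E\,W(V_n,C_n)$ and $k_0=1$, it follows that
$$\frac{|\theta|}{2\pi}\operatorname{Tr}\big(h^n\chi(J)\big)=\frac1{4\pi^2}\int_{\mathbb R^2}\sigma_n\,k_*\,d\xi,\qquad 1-k_*=\sum_{r=0}^K(-1)^r\binom Kr k_{r\tau}.$$

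We compare this with (3.1) on three regions.

- Suppose $|\xi|\le n^{-1/2+3\delta}$. Then $\tau\theta$ and $\tau J_0(\xi)$ are $O(n^{-\delta})$. Moreover $k_{r\tau}$ is a fixed smooth function of $(r\tau\theta,r\tau J_0)$. Its $K$-th difference in $r$ is therefore $O(n^{-\delta K})$, so $k_*\approx1$.
- On the rest of $[-\pi,\pi]^2$, the function $k_*$ is bounded, and $\sigma_n$ is negligible by Lemma 3(c).
- Outside this square, $k_*=O(e^{-\tau J_0/2})$ has negligible integral.

Hence $\varphi_n(\theta)\approx\frac{|\theta|}{2\pi}\operatorname{Tr}(h^n\chi(J))$. Also $0\le\chi(I)\le Ke^{-\tau I}$ and $\tau|\theta|\ge n^{-8\delta}$. So the terms with $m>m_0$ are negligible, and
$$\varphi_n(\theta)\approx\frac{|\theta|}{2\pi}\sum_{m\le m_0}\chi(I_m)\langle h^n\psi_m,\psi_m\rangle.\tag{4.2}$$

*Step 2: diagonalization.* An admissible element of weight $w$ sends $\psi_m$ into the span of the $\psi_{m'}$ with $|m'-m|\le3w$. For $m\le2m_0$, the image has norm
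$$O\big((|\theta|^{1/2}(m+1)^{3/2})^w\big)=O(n^{-w/4}).$$

Let $\mathsf U$ and $\mathsf V$ be the truncations of $U$ and $U^{-1}$ to weights less than $K$. Let $f_K$ be the truncation of $f$ to degree at most $K$, and put $E_m=e^{-f_K(I_m,\theta)}$. For self-adjoint $Y$ we have
$$\Big\|\Big(e^{iY}-\sum_{k<K}\frac{(iY)^k}{k!}\Big)\psi\Big\|\le\frac{\|Y^K\psi\|}{K!}.$$
Therefore Lemma 4 gives, for $m\le m_0+3K$,
$$h\,\mathsf U\psi_m=E_m\mathsf U\psi_m+O(n^{-K/4}).$$
Likewise $\mathsf U\mathsf V\psi_m$ and $\mathsf V\mathsf U\psi_m$ both equal $\psi_m+O(n^{-K/4})$.

In this range $|\theta|\le2I_m=o(1)$, so $0<E_m\le e^{-\omega I_m/2}$. Since $\|h\|\le1$, iteration gives
$$h^n\mathsf U\psi_m=E_m^n\mathsf U\psi_m+O(n^{1-K/4}).$$
Using matrix entries in the Hermite basis, and $|\theta|(m_0+1)\le1$, we can rewrite (4.2) as
$$\varphi_n(\theta)\approx\frac{|\theta|}{2\pi}\sum_{m\le m_0}\ \sum_{|m'-m|\le3K}\chi(I_m)\,\mathsf U_{mm'}E_{m'}^n\mathsf V_{m'm}.$$

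The matrix entries here are bounded, and $I_m=O(I_{m'})$. Hence
$$(1-\chi(I_m))E_{m'}^n=O\big((\tau I_{m'})^Ke^{-n\omega I_{m'}/2}\big)=O\big((\tau/n)^K\big),$$
so we may replace $\chi$ by $1$. Terms with $m'>m_0-3K$ are negligible. For every other $m'$, summing over $m$ gives $(\mathsf V\mathsf U)_{m'm'}\approx1$. Thus
$$\varphi_n(\theta)\approx\frac{|\theta|}{2\pi}\sum_{m\le m_0}E_m^n .$$

*Step 3: expansion in $1/n$.* Put $t=n\theta$ and $x=nI_m$. Both are $O(n^{10\delta})$, so Taylor's formula gives
$$E_m^n=e^{-\omega x}\Big(\sum_{k<K}R_k(x,t)n^{-k}+O\big(n^{(20\delta-1)K}\big)\Big).$$
The terms of (4.1) with $\nu>m_0+\frac12$ are negligible. Therefore
$$r_n(t):=\varphi_n(t/n)-\sum_{k<K}n^{-k-1}Z_k(t)=O(n^{-\delta K})\tag{4.3}$$
for $n^{-\delta}\le|t|\le n^\delta$.

*Step 4: small $t$.* By Lemma 3(a), the derivative $r_n^{(K)}$ is bounded on $[-1,1]$, uniformly in $n$. Put $\eta=n^{-\delta}$. By (4.3), the Taylor polynomial of $r_n$ at $0$ of degree $K-1$ is $O(\eta^K)$ at the points $\eta,2\eta,\dots,K\eta$. Inverting a fixed Vandermonde matrix gives
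$$r_n^{(j)}(0)=O(\eta^{K-j})\qquad(j<K).$$
As $K$ is arbitrary, this proves the expansion of $M_j(n)$.

It also extends (4.3) to $|t|\le\eta$. Now integrate (4.3) over $|t|\le n^\delta$. By Lemma 3(b), the rest of the first integral in (3.1) is negligible. This proves the expansion of $p_n$. ∎

## 5. One series governs both expansions

Define
$$A(\varepsilon,\theta)=\sum_{j\ge0}A_j(\varepsilon)\theta^j\in\overline{\mathbb Q}[[\varepsilon,\theta]]$$
by $f(A,\theta)=\varepsilon$ and $A(0,0)=0$. Its linear part is $\varepsilon/\omega$, so $A$ lies in the ideal $(\varepsilon,\theta^2)$. Consequently
$$[\theta^k]A^j\ \text{ vanishes to order at least }j-k/2\text{ in }\varepsilon.\tag{5.1}$$

For $j\ge2$, put
$$F_j(\varepsilon)=\frac1j[\theta^{j-2}]A(\varepsilon,\theta)^j,\qquad \beta_j=\pi^{-j}\sum_{\nu\in\mathbb Z+\frac12}\nu^{-j}.$$
For odd $j$ we have $\beta_j=0$. For even $j$, the number $\beta_j=2(2^j-1)\zeta(j)/\pi^j$ is rational, and $\beta_2=1$. By (5.1),
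$$N(\varepsilon,T):=\sum_{j\ge2\text{ even}}\beta_jT^jF_j(\varepsilon)\ \in\ \overline{\mathbb Q}[T][[\varepsilon]].$$

**Proposition 6.**

(a) *We have $p_n\sim\mathcal L(B)$, where $B=\partial_\varepsilon N(\varepsilon,\pi)/(4\pi^2\ell)$.*

(b) *We have $M_j(n)\sim\frac1{2\pi}\mathcal L(A_j')+(\text{a polynomial in }n)$.*

*Proof.* By Proposition 5, both claims are identities between formal series constructed from $f$. Each coefficient depends on only finitely many coefficients of $f$. So in proving these identities we may take $f$ to be a polynomial. Let $I_*>0$ be small.

(a) Fix $\nu\in\mathbb Z+\frac12$. Let $\theta_\nu(\varepsilon)$ be the solution of $f(\nu\theta,\theta)=\varepsilon$ with $\theta_\nu(0)=0$. We expand
$$\nu^{-2}\int_0^{I_*}I\,e^{-nf(I,I/\nu)}\,dI$$
by Laplace's method in two ways. First substitute $I=x/n$; then instead substitute $\varepsilon=f(I,I/\nu)$. Equating the results gives
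$$\sum_kn^{-k-2}\,\nu^{-2}\int_0^\infty xe^{-\omega x}R_k(x,x/\nu)\,dx=\mathcal L\big((\theta_\nu^2/2)'\big).$$

Each coefficient is $O(\nu^{-2})$, so we may sum over $\nu$ coefficientwise. By (4.1), the left side sums to $2\pi\sum_kn^{-k-2}\int_{\mathbb R}Z_k$. Here positive $\nu$ account for $t>0$ and negative $\nu$ for $t<0$.

On the right side, $\theta_\nu=\nu^{-1}A(\varepsilon,\theta_\nu)$. Lagrange inversion for the equation $\theta=uA(\varepsilon,\theta)$ gives $\theta^2/2=\sum_{j\ge2}u^jF_j$. By (5.1) we may set $u=1/\nu$. Hence $\sum_\nu\theta_\nu^2/2=N(\varepsilon,\pi)$, which proves (a).

(b) Write
$$\frac t{2\sinh(\alpha t/2)}=\alpha^{-1}+\sum_{r\ge1}b_rt^{2r}\alpha^{2r-1}.$$
For any polynomial $R$,
$$R(-\partial_\alpha)\alpha^{-1}=\int_0^\infty e^{-\alpha x}R(x)\,dx,\qquad R(-\partial_\alpha)\alpha^k=(-\partial_x)^k\big(e^{-\alpha x}R(x)\big)\Big|_{x=0}.$$
By (4.1) and Proposition 5, $2\pi M_j(n)$ therefore has the same expansion as the coefficient of $\theta^j$ in
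$$\int_0^{I_*}e^{-nf(I,\theta)}\,dI+\sum_{r\ge1}b_r\theta^{2r}(-\partial_I)^{2r-1}e^{-nf(I,\theta)}\Big|_{I=0}.$$

The sum contributes a polynomial in $n$, because $f(0,0)=0$. The integral equals
$$\int_{f(0,\theta)}^{f(I_*,\theta)}e^{-n\varepsilon}\,\partial_\varepsilon A(\varepsilon,\theta)\,d\varepsilon .$$
Extract its coefficient of $\theta^j$ by differentiating at $\theta=0$. The lower limit contributes a polynomial in $n$, and the upper limit contributes an exponentially small term. What remains is $\int_0^{f(I_*,0)}e^{-n\varepsilon}A_j'(\varepsilon)\,d\varepsilon\sim\mathcal L(A_j')$. ∎

Part (a) proves the first assertion of Theorem 2. Its leading term is $1/(4\ell\omega^2n^2)$. For the lazy simple walk on $H_3(\mathbb Z)$ this is $4/n^2$, in agreement with Gretete's formula $c_{2n}=(1+o(1))16^n/(2n^2)$ [Gr].

## 6. Continuation to infinity

Put $L=-\varepsilon$ and $D=d/dL$, and regard each $A_j$ as a series in $L$. From here on, $z$ denotes $e^{-L}$.

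**Proposition 7.** *Each $A_j$ converges near $L=0$ and continues analytically along $[0,\infty)$. There are an integer $d\ge1$ and a number $\kappa>0$, both independent of $j$, with the following property. Let $\mathcal P$ be the ring of convergent power series in $z^{1/d}$. Then, as germs at $L=+\infty$,*
$$A_0\in-\frac\kappa{4\pi}L^2+\mathcal PL+\mathcal P,\qquad A_j\in a_j(z)L+\mathcal P\quad(j\ge1),$$
*where $a_j\in\mathcal P$ and*
$$[z^n]\,a_j=\frac{\kappa}{2\pi}\,\frac{M_j(n)}n\qquad\text{for all integers }n\ge1.\tag{6.1}$$

*Proof.* Let $b=q_{j,r}/\lambda^r$, which is bounded on $\mathbb R^2$. Define
$$\Omega_{j,r}(L)=\int_{\{y\in\mathbb R^2:\ \log\lambda(y)\le L\}}b(y)\,dy .$$
The function $\log\lambda$ is even and proper, has positive definite Hessian, and vanishes at $0$. Polar coordinates therefore show that $\Omega_{j,r}$ is analytic for $L>0$.

*Step 1: the germ at $L=0$.* Near $0$, write $\log\lambda(y)=\frac12y^TQ(y)y$, where $Q$ is symmetric, even, real analytic, and $Q(0)=\Sigma$. The local coordinate $w=Q(y)^{1/2}y$ preserves both $\mathbb R^2$ and $i\mathbb R^2$. In this coordinate, $\log\lambda=(w_1^2+w_2^2)/2$.

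Write $b\,dy=\tilde b(w)\,dw$. Then
$$\Omega_{j,r}'(L)=\int_0^{2\pi}\tilde b\big(\sqrt{2L}\cos\alpha,\ \sqrt{2L}\sin\alpha\big)\,d\alpha,$$
which is a convergent power series in $L$. Using the same coordinate on $i\mathbb R^2$, Laplace's method gives
$$\int_{[-\pi,\pi]^2}q_{j,r}(i\xi)\,\lambda(i\xi)^{n-r}\,d\xi\sim\mathcal L\big(\Omega_{j,r}'(-\varepsilon)\big).$$

Insert this into (3.1) and (3.2), and use the identity $n\mathcal L(u)=\mathcal L(u')+u(0)$. Comparing negative powers of $n$ with Proposition 6(b) gives
$$DA_j=-\frac1{2\pi}\sum_{r\le2j}\binom{-D}{r}\Omega_{j,r}'.\tag{6.2}$$
This proves convergence and analytic continuation.

*Step 2: the germ at infinity.* In the coordinates $e^{y_1},e^{y_2}$, the function $\Omega_{j,r}$ is the integral of a rational function over the compact semialgebraic set $\{\lambda\le e^L\}$. By the theorem on log-analytic volumes, for large $L$ the function $\Omega_{j,r}'$ is a polynomial in $L$ whose coefficients are convergent Puiseux series in $z$.

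Consequently the transform
$$\int_0^\infty e^{-sL}\,\Omega_{j,r}'(L)\,dL=\int_{\mathbb R^2}b(y)\,\lambda(y)^{-s}\,dy\tag{6.3}$$
continues meromorphically in $s$. A term $cz^\alpha L^k$ produces exactly the polar term $c\,k!\,(s+\alpha)^{-k-1}$. We find these poles from the right side, by the usual toric decomposition.

Let $\Delta$ be the convex hull of the planar steps. It contains $0$ in its interior. Subdivide its normal fan into cones, each spanned by a basis $u_1,u_2$ of $\mathbb Z^2$. On each cone, a single vertex $v_*$ maximizes $v\cdot y$ over $v\in\Delta$. The numbers $\alpha_i=v_*\cdot u_i$ are positive integers.

Parametrize the cone by $y=-u_1\log x_1-u_2\log x_2$ with $x\in(0,1]^2$. Then
$$\lambda=x_1^{-\alpha_1}x_2^{-\alpha_2}\Lambda(x),\qquad q_{j,r}=x_1^{-r\alpha_1}x_2^{-r\alpha_2}\tilde q(x),$$
where $\Lambda$ and $\tilde q$ are polynomials and $\Lambda>0$ on $[0,1]^2$. The cone contributes
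$$\int_{[0,1]^2}x_1^{\alpha_1s-1}x_2^{\alpha_2s-1}\,\tilde q\,\Lambda^{-s-r}\,dx$$
to (6.3).

Apply Taylor's formula in each variable. The poles have order at most $2$ and lie in $-(\alpha_1\alpha_2)^{-1}\mathbb Z_{\ge0}$. For an integer $n\ge r$, the coefficient of $(s+n)^{-2}$ is
$$\frac1{\alpha_1\alpha_2}[x_1^{n\alpha_1}x_2^{n\alpha_2}]\,\tilde q\,\Lambda^{n-r}=\frac1{\alpha_1\alpha_2}\operatorname{CT}\big(q_{j,r}\lambda^{n-r}\big).$$
Here $\operatorname{CT}$ is the constant term of a Laurent polynomial in $e^{y_1},e^{y_2}$.

Let $d$ be a common multiple of the numbers $\alpha_1\alpha_2$, and let $\kappa=\sum(\alpha_1\alpha_2)^{-1}$, summed over the cones. We have shown that
$$\Omega_{j,r}'\in u_{j,r}L+\mathcal P,\qquad u_{j,r}\in\mathcal P,\qquad [z^n]u_{j,r}=\kappa\operatorname{CT}(q_{j,r}\lambda^{n-r})\quad(n\ge r).$$

*Step 3: identification of the coefficients.* On $\mathcal P[L]$ the derivation $D$ acts as $\partial_L-z\partial_z$. By (6.2), $DA_j\in w_jL+\mathcal P$ for some $w_j\in\mathcal P$. By (3.2), for every integer $n\ge0$,
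$$[z^n]w_j=-\frac\kappa{2\pi}\sum_{r\le\min(2j,n)}\binom nr\operatorname{CT}(q_{j,r}\lambda^{n-r})=-\frac\kappa{2\pi}M_j(n).$$
Finally, $M_0(0)=1$, and $M_j(0)=0$ for $j\ge1$. Integrating in $L$ proves the proposition. ∎

## 7. Proof of Theorem 2

Suppose that $B$ is D-algebraic. By Proposition 6(a), so is $N(\varepsilon,\pi)$.

**Step 1: replace $\pi$ by an indeterminate.** The condition that a differential polynomial of given order and degree annihilate $N(\varepsilon,\pi)$ is a linear system in its coefficients. This system is defined over $\overline{\mathbb Q}(\pi)$, so it has a nonzero solution over that field. Clearing denominators gives a nonzero $P\in\overline{\mathbb Q}[T,Y_0,\dots,Y_r]$ such that
$$P(T,N,DN,\dots,D^rN)=0\tag{7.1}$$
holds at $T=\pi$.

Each coefficient in $\varepsilon$ of the left side lies in $\overline{\mathbb Q}[T]$ and vanishes at $\pi$. Since $\pi$ is transcendental, (7.1) holds identically in $T$.

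**Step 2: continue the equation to infinity.** Now expand (7.1) in powers of $T$. Each coefficient is a polynomial relation among finitely many $A_j$ and their derivatives. By Proposition 7, these relations persist along $0\le L<\infty$.

An element of $\mathcal P[L]$ is determined by its germ at $+\infty$. Hence (7.1) holds in $\mathcal R[[T]]$, where
$$\mathcal R=\mathbb C[[z^{1/d}]][L],\qquad D=\partial_L-z\partial_z .$$
From now on $L$ and $z$ are independent formal variables.

We use the following *specialization principle* twice. Suppose that $Y$ satisfies a nonzero differential polynomial whose coefficients are polynomial in a constant parameter. Suppose also that $Y$ involves only nonnegative powers of that parameter. Divide the polynomial by the highest possible power of the parameter, and then set the parameter to zero. The result is a nonzero equation for the specialization of $Y$.

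Applied to $T^{-2}N$ at $T=0$, this shows that $F_2$ is D-algebraic over $\mathbb C$. Hence
$$N^*=N-T^2F_2=\sum_{j\ge4\text{ even}}\beta_jT^jF_j$$
is D-algebraic over $\mathbb C(T)$. Choose a nonzero equation for it with coefficients in $\mathbb C[T]$.

**Step 3: take a scaling limit.** Put $\gamma=-\kappa/(4\pi)$. By definition,
$$F_j=\frac1j\sum_{k_1+\dots+k_j=j-2}A_{k_1}\cdots A_{k_j}.$$
By Proposition 7, a product with exactly $m$ nonzero indices has degree at most $2j-m$ in $L$. For $j\ge4$ we have $m\ge1$, and the terms with $m=1$ contribute $A_0^{j-1}A_{j-2}$ in total. Therefore
$$F_j=\gamma^{j-1}a_{j-2}(z)L^{2j-1}+(\text{lower powers of }L).\tag{7.2}$$

Let $\eta$ and $x$ be new constants. The substitution
$$L\mapsto L+\eta^{-1},\qquad T\mapsto i\pi x\eta^2/\gamma,\qquad z^{1/d}\mapsto z^{1/d}$$
defines a homomorphism $\mathcal R[[T]]\to\mathcal R[\eta^{\pm1}][[x]]$ that commutes with $D$. By (7.2), it sends $N^*$ to $(\eta/\gamma)Y$, where $Y\in\mathcal R[\eta][[x]]$ and
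$$Y|_{\eta=0}=\Psi:=\sum_{k\ge2\text{ even}}\beta_{k+2}(i\pi x)^{k+2}a_k(z).$$

The equation for $N^*$ becomes an equation for $Y$ with coefficients in $\mathbb C[x,\eta]$. It is nonzero, since distinct monomials remain distinct. By the specialization principle, $\Psi$ is D-algebraic over $\mathbb C(x)$.

**Step 4: recover the area distribution.** The automorphisms $z^{1/d}\mapsto e^{2\pi im/d}z^{1/d}$ commute with $D$. So the average of $\Psi$ under them is also D-algebraic over $\mathbb C(x)$. Averaging removes exactly the nonintegral powers of $z$.

Apply $z\partial_z$ to this average and divide by $-\kappa x^2/(2\pi)$. By (6.1) and the definitions of $M_k$ and $\beta_{k+2}$, the result is $\Theta=\sum_{n\ge1}\Theta_n(x)z^n$, where
$$\begin{aligned}\Theta_n(x)&=\sum_{k\ge2\text{ even}}\ \sum_{\nu\in\mathbb Z+\frac12}\nu^{-k-2}\,\frac{x^k}{k!}\,\mathbb E[C_n^k;V_n=0]\\&=\sum_{\nu\in\mathbb Z+\frac12}\nu^{-2}\,\mathbb E\big[\cosh(xC_n/\nu)-1;\ V_n=0\big].\end{aligned}\tag{7.3}$$
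Thus $P_1(x,\Theta,D\Theta,\dots)=0$ for some nonzero complex polynomial $P_1$.

Each $\Theta_n$ is entire in $x$. The coefficient of each power of $z$ in this equation involves only finitely many $\Theta_n$. We may therefore substitute any number for $x$. Choose $x_0>0$ with $P_1(x_0,\cdot)\ne0$. Then the formal series
$$\sum_{n\ge1}\Theta_n(x_0)z^n$$
is D-algebraic over $\mathbb C$.

**Step 5: large squares.** The support of $\mu$ is symmetric, generates $\Gamma$ and contains $e$. So there is an $R$ such that each of $g_1^{\pm1},g_2^{\pm1}$ is a product of exactly $R$ elements of the support. A square of side $k$ has area $k^2$, that is,
$$g_1^kg_2^kg_1^{-k}g_2^{-k}=(0,k^2).$$

Let $\mu_{\min}$ be the smallest positive value of $\mu$. All terms in (7.3) are nonnegative at $x=x_0$. Keeping only this one word and the term $\nu=\frac12$ gives
$$\Theta_{4Rk}(x_0)\ge\mu_{\min}^{4Rk}\big(\cosh(2x_0k^2)-1\big).$$
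The logarithm of the right side is $2x_0k^2+O(k)$. Maillet's theorem, on the other hand, gives $\log\Theta_{4Rk}(x_0)\le Ck\log k$ for large $k$.

This contradiction proves Theorem 2, and with it Theorem 1 and the Corollary. ∎
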